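\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Rem}[Cor]{Remark}

\def\C{{\mathbb C}} \def\N{{\mathbb N}}
\def\cL{{\mathcal L}} \def\cO{{\mathcal O}} \def\cN{{\mathcal N}}
\def\cI{{\mathcal I}} \def\cJ{{\mathcal J}}
\def\fa{{\mathfrak a}} \def\fb{{\mathfrak b}} \def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}} \def\fD{{\mathfrak D}}
\def\IL{{\mathrm{IL}}}
\def\onL{\vert_{\cL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\AR}{ar}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\jet}{jet}

\begin{document}

\title{Effective local algebra of Noetherian functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
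We solve the following problem: \emph{bound the local algebra of an ideal
generated by Noetherian functions, including its nilpotents and embedded
components, using only degrees and dimensions}. Let $\cL$ be a leaf of a
nonsingular polynomial differential system in $\C^N$. Let $\cN\subset\cO^r$
be a module of holomorphic germs on $\cL$, defined by linear equations whose
coefficients are polynomials of degree $d$. We prove that
$\cN\cap\cJ^{k+B}\cO^r\subset\cJ^k\cN$ for every ideal $\cJ$ and every $k$,
where $B$ is polynomial in $d$ and in the number of equations, and doubly
exponential in $N$. Bounds of the same form follow for ideal membership,
standard bases, syzygies, radicals, and the multiplicities of all isolated and
embedded components. The leaf may have any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cL\subset\C^N$ be an $n$-dimensional leaf of a system of polynomial
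vector fields. The restrictions of polynomials to $\cL$ are called
\emph{Noetherian functions}. They include exponential, abelian and modular
functions and periods of algebraic families, away from their singularities.
This paper is concerned with the following question: \emph{do germs of
Noetherian functions have an effective commutative algebra, as polynomials do,
with bounds depending only on degrees and dimensions}?

The corresponding question about zero sets goes back to Khovanskii, who
settled it for real Pfaffian functions \cite{Kho}. Gabrielov \cite{Gab}
treated complex Pfaffian germs, and Gabrielov and Khovanskii \cite{GK} bounded
the multiplicity of an isolated common zero of Noetherian functions.
Non-isolated zeros are harder. For $n=2$, Binyamini and Novikov \cite{BN12}
bounded the intersection multiplicity that remains after the common branches
of two Noetherian curves are removed. In \cite{BN15} they bounded the number
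of isolated zeros born in a Noetherian deformation, in any dimension, and
deduced an effective \L ojasiewicz inequality. Binyamini \cite{Bin} later
proved Khovanskii's conjecture for arbitrary deformations, together with
effective o-minimality.

These results concern zero sets, intersection numbers and rates of vanishing.
Such data do not control an ideal. For example, the ideals
$\langle x^2,y^2,xyz^k\rangle$ all have the same integral closure, while their
embedded components at the origin have length $k$. For polynomial ideals the
finer structure is controlled by Hermann's theorem \cite{Her}. Its proof
produces new polynomials at every step, as syzygies, quotients and common
factors. It does not carry over to a leaf, because the germs obtained in this
way are not known to be Noetherian of comparable complexity. This difficulty
already appears in \cite{BN12}. Van der Hoeven \cite{vdH} showed that standard
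bases of differentially algebraic ideals can be computed by repeated
Weierstrass division, but this procedure does not give polynomial degree
bounds.

We answer the question affirmatively. Let $\cO$ be the ring of germs at a
point of $\cL$, and let $\delta$ bound the degrees of the vector fields. Let
$\cN\subset\cO^r$, with $r\le d$, be generated by vectors of Noetherian
functions of degree at most $d$. More generally, $\cN$ may be defined by $d$
linear equations with such coefficients and with auxiliary unknowns. Our main
result, Theorem~\ref{thm:main}, states that
\begin{equation}\label{eq:intro}
  \cN\cap\cJ^{k+B}\cO^r\subset\cJ^k\cN,
  \qquad B=(2d\delta)^{(2N)^{O(N)}},
\end{equation}
for every $k$ and \emph{every} ideal $\cJ\subset\cO$. The ideal $\cJ$ need not
have anything to do with the differential system.

This one inclusion controls the local algebra. Membership in an ideal
generated by Noetherian functions is decided by jets of order polynomial in
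$d$ (Corollary~\ref{cor:first}). The radical of such an ideal again
satisfies~\eqref{eq:intro} (Theorem~\ref{thm:radical}). Standard bases have
degree polynomial in $d$, and so does the total multiplicity of all components,
isolated or embedded (Theorem~\ref{thm:mult}). The theorem of \cite{BN12} is
the case of two generators and $n=2$. As far as we know, no bound polynomial in
$d$ was available for ideal membership, standard bases or embedded components
when $n>2$. A doubly exponential dependence on the dimension is unavoidable
(Remark~\ref{rem:MM}).

The existence of some $B$ in~\eqref{eq:intro} for a given module is Huneke's
uniform Artin--Rees theorem \cite{Hun}. From his proof we take the use of
Jacobians together with the Brian\c con--Skoda theorem. From \cite{BN12} we
take the idea of enlarging an object on the leaf and a polynomial ideal
together, until the zero set of the ideal disappears. The transversal jets used
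below are related to the operators of \cite{Pal,BN:op}, and the induction
through Newton's lemma is in the spirit of Greenberg \cite{Gre}. The new
ingredients are a division procedure along the intersection of the leaf with an
algebraic stratum, and the lemma in the Appendix. That lemma uses the
holomorphic first integrals of the system to separate the leaf from the
stratum with an exponent independent of the degrees.

We do not treat singular points of the system, or the ideal of an individual
analytic branch. For the geometric invariants already bounded in
\cite{GK,BN15}, those papers give a better dependence on $N$ when $n$ is small.

\section{Setup and notation}

Let $X=\C^N$, $N=n+m$, with coordinates $x_1,\dots,x_n,y_1,\dots,y_m$, and let
\begin{equation}
  \xi_i=\frac{\partial}{\partial x_i}+\sum_{j=1}^m g_{ij}\frac{\partial}{\partial y_j},
  \qquad i=1,\dots,n,
\end{equation}
where the $g_{ij}$ are polynomials of degree at most $\delta$, with
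$\delta\ge1$. Throughout, $\cL$ is the germ at a point $p$ of an
$n$-dimensional manifold tangent to all the $\xi_i$. We take $p=0$. The $x_i$
are coordinates on $\cL$, and $\xi_i$ acts on $\cL$ as
$\partial/\partial x_i$. We do not assume that the $\xi_i$ commute away from
$\cL$. A nonsingular leaf of $n$ commuting polynomial vector fields, as in
\cite{BN12}, is brought to this form by adjoining the $n$ flow times as
coordinates.

We write $\cO$ for the ring of holomorphic germs on $\cL$ at $p$, $\fm$ for its
maximal ideal, and $\cO_z$ for the local ring at a nearby point $z\in\cL$.
Polynomials act on $\cO$ by restriction. For a polynomial matrix $A$ we write
$\im A$ for the $\cO$-module generated by its columns. The zero set in $X$ of a
polynomial ideal $P$ is $Z(P)$.

All $O(\cdot)$ constants are absolute. We write $\eff(d)$ for a quantity of the
form $(2d\delta)^{(2N)^{O(N)}}$. Both $\eff(\eff(d))$ and
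$\eff(d)^{2^{O(n)}}$ are again of this form.

\begin{Def}\label{def:sub}
  A submodule $\cN\subset\cO^r$ is \emph{sub-Noetherian of complexity $d$} if
  \begin{equation}\label{eq:sub}
    \cN=\{v\in\cO^r: Cv\in\im A\}
  \end{equation}
  for polynomial matrices $C,A$ of degree at most $d$ with $r'$ rows, where
  $r,r'\le d$. The number of columns of $A$ is arbitrary. The same formula
  defines $\cN_z\subset\cO_z^r$ for $z$ near $p$.
\end{Def}

With $C$ the identity we obtain all modules generated by vectors of Noetherian
functions, and with $A=0$ we obtain their modules of syzygies. The sum and the
intersection of two modules of complexity $d$ have complexity $2d$. The
quotient $\cN:F$ by a polynomial $F$ has complexity $d+\deg F$.

\begin{Def}
  The \emph{Artin--Rees number} $\AR(\cN)$ of a submodule $\cN\subset\cO^r$ is
  the least $B$ such that $\cN\cap\cJ^{k+B}\cO^r\subset\cJ^k\cN$ for all ideals
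  $\cJ\subset\cO$ and all $k\ge0$.
\end{Def}

We use the following known facts.

\begin{itemize}
\item[(F1)] The union $\IL\subset X$ of all $n$-dimensional integral manifolds
  of the $\xi_i$ is the zero set of polynomials of degree $(2N\delta)^{O(N)}$
  \cite[Theorem~4]{GK}. For commuting fields $\IL=X$.
\item[(F2)] The degrees of the irreducible components of a set defined by
  polynomials of degree at most $D$ add up to at most $D^N$. An irreducible
  variety is the zero set of polynomials whose degrees do not exceed its own.
  Linear projections do not increase the degree \cite{Hei}.
\item[(F3)] If $P$ is generated in degree at most $D$, where $D\ge3$, and a
  polynomial $F$ vanishes on $Z(P)$, then $F^{D^N}\in P$ \cite{Kol,Jel}.
\item[(F4)] Let $\fa,\fb\subset\cO$ be ideals and $k,l\ge n$. Suppose that
  $\ord_\gamma f\ge k\ord_\gamma\fa+l\ord_\gamma\fb$ for every holomorphic arc
  $\gamma\colon(\C,0)\to(\cL,p)$. Then $f\in\fa^{k-n}\fb^{l-n}$.
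\end{itemize}

The last fact is the Brian\c con--Skoda theorem for two ideals. Its hypothesis
says that $f$ is integral over $\fa^k\fb^l$ \cite{LT}, so $f$ lies in the
multiplier ideal of $\fa^k\fb^l$. For ideals of finite colength, which are
generated by polynomials in $x$, one concludes by applying Skoda's theorem
\cite[Theorem~9.6.21]{Laz} to each of them. In general one adds $\fm^\nu$ to
both ideals, lets $\nu\to\infty$, and uses Krull's intersection theorem.

We also need first integrals. Near $p$, the map
\begin{equation}
  \Phi(x,u)=e^{x_1\xi_1}\cdots e^{x_n\xi_n}(0,u)
\end{equation}
is a biholomorphism, so it defines holomorphic functions $u_1,\dots,u_m$ on a
neighborhood of $p$ in $X$. Clearly $\cL=\{u=0\}$.

\begin{Lem}\label{lem:u}
  At every point of $\IL$ near $p$, the forms $du_1,\dots,du_m$ span the same
  space as the forms $\omega_j=dy_j-\sum_i g_{ij}\,dx_i$, $j=1,\dots,m$.
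\end{Lem}
\begin{proof}
  A trajectory of $\xi_i$ starting in $\IL$ stays in $\IL$ for small time. As
  $\IL$ is algebraic, it stays there by analytic continuation. Hence
  $\Phi(x,u)\in\IL$ implies $(0,u)\in\IL$. For small $x'$, the map
  $x'\mapsto\Phi(x',u)$ then parametrizes the integral manifold through
  $(0,u)$. Therefore $\partial\Phi/\partial x'_i=\xi_i\circ\Phi$ for small $x'$,
  and by analytic continuation also at $x'=x$. So the common kernel of the
  $du_j$ at $\Phi(x,u)$ is spanned by the $\xi_i$.
\end{proof}

\section{Pairs and their extensions}

We follow a module on the leaf together with a polynomial ideal that
annihilates its quotient. For $\cN$ as in~\eqref{eq:sub} put
$\cN^+=\im C+\im A\subset\cO^{r'}$. This module depends on the chosen
presentation.

\begin{Def}
  Let $D\ge\max(3,N,\delta)$. A \emph{pair of degree $D$} consists of a
  polynomial ideal $P$ generated in degree at most $D$ and a sub-Noetherian
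  module $\cN\subset\cO^r$ of complexity $D$, such that
  \begin{equation}
    Z(P)\subset\IL,\qquad P\cO^r\subset\cN,\qquad \AR(\cN^+)\le D.
  \end{equation}
\end{Def}

If $Z(P)$ is empty then $\cN=\cO^r$ and $\AR(\cN)=0$. The aim of this section
is the following proposition, which lets us reach that case.

\begin{Prop}\label{prop:extension}
  Let $(P,\cN)$ be a pair of degree $D$ with $Z(P)\ne\emptyset$. There is a
  polynomial $h$ such that $(P+\langle h\rangle,\ \cN+h\cO^r)$ is a pair of
  degree $D^{O(N^2)}$, $\dim Z(P+\langle h\rangle)<\dim Z(P)$, and
  \begin{equation}
    \AR(\cN)\le\AR(\cN+h\cO^r)+8D^N .
  \end{equation}
\end{Prop}

The polynomial $h$ will be a sum of contributions, one for each irreducible
component of $Z(P)$. Until subsection~\ref{sub:proof} we fix one component
$V$, of codimension $e$, and we put $E=D^N$.

\subsection{The stratum of a component}\label{sub:stratum}

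This subsection involves only the ideal $P$. We make four choices.

First, choose polynomials $G=(G_1,\dots,G_e)$ of degree at most $E$ that vanish
on $V$ and have independent differentials at its generic point. To do so, take
a transcendence basis of $\C(V)$ among the coordinates. For each remaining
coordinate, take the irreducible equation relating it to this basis on $V$.
The degree bound follows from (F2). Let $\fa\subset\cO$ be the ideal generated
by the $G_j$.

Second, $V$ is an irreducible component of both $Z(P)$ and $\{G=0\}$. By (F2)
there is a polynomial $Q$ of degree at most $E+E^N$ that vanishes on all other
components of these two sets but not on $V$. For every constant linear
combination $G_0$ of the $G_j$, the product $QG_0$ vanishes on $Z(P)$. The
powers $G_0^E$ span all monomials of degree $E$ in the $G_j$, so (F3) gives
\begin{equation}\label{eq:null}
  Q^E\langle G\rangle^E\subset P .
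\end{equation}

Third, let $c$ be the generic rank of the matrix $(\xi_iG_j)$ on $V$. After
renumbering we may assume that
\begin{equation}
  \Delta=\det(\xi_iG_j)_{1\le i,j\le c}
\end{equation}
does not vanish identically on $V$. Empty determinants are equal to $1$.

Fourth, the system of forms $dG_1,\dots,dG_e,\omega_1,\dots,\omega_m$ has rank
at most $m+c$ everywhere on $V$, with equality at the generic point. Put
$q=m+c-e$. Choose $q$ of the $\omega_j$ which, together with all the $dG_j$,
are generically independent on $V$. Let $\Gamma$ be a maximal minor of these
$m+c$ forms that does not vanish identically on $V$.

The product $H=H_V=Q\Delta\Gamma$ has degree $D^{O(N^2)}$ and does not vanish
identically on $V$. For a polynomial multiple $h$ of $H$ we put
\begin{equation}
  W(h)=\{z\in\cL\cap V: h(z)\ne0\}=\{z\in\cL: G(z)=0,\ h(z)\neq0\}.
\end{equation}
Statements about $W(h)$ always refer to its points near $p$. The set may be
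empty.

\begin{Lem}\label{lem:smooth}
  Near each of its points, $W(h)$ coincides with the smooth submanifold
  $\{G_1=\dots=G_c=0\}$ of $\cL$.
\end{Lem}
\begin{proof}
  Near such a point $V$ is the manifold $\{G=0\}$, of dimension $N-e$. By
  Lemma~\ref{lem:u} the map $u|_V$ has constant rank $q$ there. Its fiber
  $V\cap\cL$ is therefore a manifold of dimension $N-e-q=n-c$. It lies in
  $\cL\cap\{G_1=\dots=G_c=0\}$, which is smooth of the same dimension because
  $\Delta\ne0$.
\end{proof}

The next lemma converts vanishing on the stratum into ideal membership at $p$.

\begin{Lem}\label{lem:contact}
  Let $h$ be a multiple of $H$, let $\kappa\ge n$ and $l\ge\kappa+n$, and let
  $\cJ\subset\cO$ be an ideal. If $f\in\cJ^l$ vanishes to order at least
  $\kappa$ at every point of $W(h)$, then
  \begin{equation}
    h^{2\kappa}f\in\fa^{\kappa-n}\cJ^{\,l-\kappa-n}.
  \end{equation}
\end{Lem}
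\begin{proof}
  Let $\gamma$ be an arc in $(\cL,p)$, and let $a,b,j$ be the orders of
  $\fa,h,\cJ$ along $\gamma$. By (F4) it suffices to prove
  \begin{equation}\label{eq:arc}
    2\kappa b+\ord_\gamma f\ge\kappa a+(l-\kappa)j .
  \end{equation}
  We have $\ord_\gamma f\ge lj$. This gives~\eqref{eq:arc} if $a\le 2b$, and
  also if $a-b\le j$. So suppose that $a>2b$ and $a-b>j$. If $a=\infty$, then
  $\gamma(t)\in W(h)$ for $t\ne0$ and $f$ vanishes on $\gamma$. Otherwise
  Lemma~\ref{lem:lift} of the Appendix gives an arc $\tilde\gamma$ in $(\cL,p)$
  with $\tilde\gamma(t)\in W(h)$ for $t\neq0$ and
  $\tilde\gamma\equiv\gamma\bmod t^{a-b}$. In particular
  $\ord_{\tilde\gamma}\cJ\ge j$. In the coordinates $x$,
  \begin{equation}
    f(\gamma)=\sum_{\alpha\in\N^n}\frac1{\alpha!}
    \frac{\partial^{|\alpha|}f}{\partial x^\alpha}(\tilde\gamma)\,(\gamma-\tilde\gamma)^\alpha .
  \end{equation}
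  The terms with $|\alpha|<\kappa$ vanish. Since differentiation maps $\cJ^i$
  into $\cJ^{i-1}$, every other term has order at least
  \begin{equation}
    |\alpha|(a-b)+\max(l-|\alpha|,0)\,j\ \ge\ \kappa(a-b)+(l-\kappa)j .
  \end{equation}
  This proves~\eqref{eq:arc}.
\end{proof}

\subsection{Transversal jets}

In this subsection and the next, assume that $H\onL\not\equiv0$. Where
$\Delta\ne0$, the functions $G'=(G_1,\dots,G_c)$ and $x''=(x_{c+1},\dots,x_n)$
are local coordinates on $\cL$. Let $\partial_1,\dots,\partial_c$ be the
partial derivatives with respect to $G'$. By Cramer's rule, $\Delta\partial_i$
is a combination of $\xi_1,\dots,\xi_c$ with polynomial coefficients. It raises
degrees by at most $2NE$, and also $\deg\Delta\le2NE$. Induction on $|\alpha|$
and the quotient rule give the following.
\begin{itemize}
\item[(J1)] The operator $\Delta^{2|\alpha|}\partial^\alpha$ maps $\cJ^l$ into
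  $\cJ^{l-|\alpha|}$. It maps the restriction of a polynomial of degree $d$ to
  the restriction of a polynomial of degree at most $d+4NE|\alpha|$. If $h$ is
  a multiple of $H$ with $h\onL\not\equiv0$, then $\partial_i$ maps
  $h^{-M}\cJ^l$ into $h^{-M-2}\cJ^{l-1}$.
\end{itemize}

Fix an integer $\kappa\ge1$. For a function or vector $f$ put
\begin{equation}
  \jet f=(\partial^\alpha f/\alpha!)_{\alpha\in\N^c,\ |\alpha|<\kappa}.
\end{equation}
There are at most $\kappa^n$ indices $\alpha$. Lemma~\ref{lem:smooth} and the
Leibniz rule give two more properties.
\begin{itemize}
\item[(J2)] If $\jet f=0$ on $W(h)$ near a point $z\in W(h)$, then
  $f\in\langle G'\rangle^\kappa\cO_z$. In particular $f$ vanishes to order at
  least $\kappa$ at $z$.
\item[(J3)] For a polynomial matrix $T$ there is a polynomial matrix
  $\mathbf T$ such that $\Delta^{2\kappa}\jet(Tw)=\mathbf T\jet w$ for all $w$.
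  It has at most $\kappa^n$ times as many rows as $T$, and its degree is at
  most $\deg T+4NE\kappa$.
\end{itemize}

Conversely, jets can be prescribed. For a tuple
$\mathbf w=(w_\beta)_{|\beta|<\kappa}$ define
\begin{equation}\label{eq:sigma}
  \sigma\mathbf w=\sum_{|\alpha|,|\beta|<\kappa}
  (G')^\beta\,\frac{(-G')^\alpha}{\alpha!}\,\partial^\alpha w_\beta .
\end{equation}
By Taylor's formula,
$\sigma\mathbf w\equiv\sum_\beta(G')^\beta w_\beta(0,x'')$ modulo
$\langle G'\rangle^\kappa$ in the coordinates $(G',x'')$. This gives the last
property.
\begin{itemize}
\item[(J4)] If $\mathbf w$ is holomorphic off $\{h=0\}$, then so is
  $\sigma\mathbf w$, and $\jet\sigma\mathbf w=\mathbf w$ on $W(h)$.
\end{itemize}

\subsection{Generators along the stratum}

A sub-Noetherian module is not given by Noetherian generators. We now construct
such generators along the stratum.

\begin{Lem}\label{lem:gen}
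  There exist a multiple $h_1$ of $H$, not vanishing identically on $V$, and a
  polynomial matrix $A_0$ with $r$ rows, both of degree $D^{O(N^2)}$, with the
  following properties. The columns of $A_0$ lie in $\cN$, and they generate
  $\cN_z$ at every $z\in W(h_1)$.
\end{Lem}
\begin{proof}
  Take $\kappa=E+n+D$ and $T=(C\mid -A)$. Thus $v\in\cN_z$ if and only if
  $T(v,w)=0$ for some $w$. Let $\mathbf T$ be as in (J3), and let $\rho$ be its
  generic rank on $V$. Choose a $\rho\times\rho$ minor $\mu_1$ that does not
  vanish identically on $V$, and put $h_1=H\mu_1$. As $\rho\le D\kappa^n$, all
  $\rho\times\rho$ minors have degree $D^{O(N^2)}$.

  For each column of $\mathbf T$ outside the chosen minor, Cramer's rule gives
  a polynomial vector $\mathbf e_i$ of degree $D^{O(N^2)}$. Its entry in that
  column is $\mu_1$, and its entries in the other columns outside the minor are
  zero. These vectors form a basis of $\ker\mathbf T(z)$ at every $z\in V$ with
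  $\mu_1(z)\ne0$. By (J1),
  \begin{equation}
    (v_i,w_i)=\Delta^{2\kappa}\sigma\mathbf e_i
  \end{equation}
  is the restriction of a polynomial vector of degree $D^{O(N^2)}$.

  By (J2)--(J4), $T(v_i,w_i)$ vanishes to order $\kappa$ on $W(h_1)$. Apply
  Lemma~\ref{lem:contact} with $\cJ=\cO$, and then $\AR(\cN^+)\le D$:
  \begin{equation}
    h_1^{2\kappa}\,T(v_i,w_i)\in\cN^+\cap\fa^{E+D}\cO^{r'}\subset\fa^E\cN^+ .
  \end{equation}
  So this vector equals $T(v',w')$ for some $v'\in\fa^E\cO^r$ and some $w'$.
  Hence $h_1^{2\kappa}v_i-v'\in\cN$. By~\eqref{eq:null} we have
  $h_1^Ev'\in P\cO^r\subset\cN$. Therefore $h_1^{2\kappa+E}v_i\in\cN$. Let the
  columns of $A_0$ be these vectors, together with the products of the
  generators of $P$ with the unit vectors.

  Now let $z\in W(h_1)$, and let $T(v,w)=0$ near $z$. On $W(h_1)$ near $z$, the
  vector $\jet(v,w)$ lies in $\ker\mathbf T$. It therefore equals
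  $\sum c_i\mathbf e_i$ with holomorphic coefficients $c_i$. Extend the $c_i$
  to $\cO_z$ as functions of $x''$ alone. Then $(v,w)-\sum c_i\sigma\mathbf e_i$
  has zero jet on $W(h_1)$, so its entries lie in
  $\langle G'\rangle^\kappa\cO_z$. This ideal is contained in $P\cO_z$,
  by~\eqref{eq:null} and $Q(z)\neq0$. Since $h_1(z)\ne0$, it follows that $v$
  is a combination of the columns of $A_0$.
\end{proof}

\subsection{Division along the stratum}

\begin{Prop}\label{prop:division}
  There is a multiple $h_V$ of $H$, of degree $D^{O(N^2)}$ and not vanishing
  identically on $V$, with the following property. Let $\cJ\subset\cO$ be an
  ideal and $k\ge0$. If $v\in\cJ^{k+8E}\cO^r$ and $v\in\cN_z$ for all
  $z\in W(h_V)$, then $h_Vv\in\cJ^k\cN$.
\end{Prop}
\begin{proof}
  If $H\onL\equiv0$, take $h_V=H$. Otherwise let $h_1,A_0$ be as in
  Lemma~\ref{lem:gen}, and now use jets of order $\kappa=E+n\le 2E$. Let
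  $\mathbf A$ be the matrix attached to $A_0$ by (J3), and let $\rho$ be its
  generic rank on $V$. Choose a $\rho\times\rho$ minor $\mu$ that does not
  vanish identically on $V$, and put
  \begin{equation}
    h=h_1\mu,\qquad h_V=h^{5\kappa}.
  \end{equation}
  The degree of $h_V$ is $D^{O(N^2)}$. We may assume $h\onL\not\equiv0$, since
  otherwise the conclusion is trivial.

  Put $l=k+4\kappa$, so that $v\in\cJ^l\cO^r$. Consider the linear system
  \begin{equation}\label{eq:cramer}
    \mathbf A\mathbf w=\Delta^{2\kappa}\jet v .
  \end{equation}
  By (J1), the entries of the right hand side lie in $\cJ^{l-\kappa}$. Set the
  unknowns outside the chosen minor equal to zero, and solve the $\rho$
  equations of the minor by Cramer's rule. This gives a tuple $\mathbf w$ with
  entries in $h^{-1}\cJ^{l-\kappa}$.

  At a point $z\in W(h)$, the germ $v$ is a combination of the columns of
  $A_0$. By (J3), the system~\eqref{eq:cramer} is therefore solvable at $z$.
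  The rank of $\mathbf A(z)$ is exactly $\rho$, and $\mu(z)\neq0$. Hence
  $\mathbf w$ satisfies \emph{all} the equations~\eqref{eq:cramer} on $W(h)$.

  Let $w=\sigma\mathbf w$. By (J1) and~\eqref{eq:sigma}, the entries of
  $h^{2\kappa+1}w$ lie in $\cJ^{l-2\kappa}$. By (J3) and (J4), $v-A_0w$ has
  zero jet on $W(h)$. Thus
  \begin{equation}
    R=h^{2\kappa+1}(v-A_0w)\in\cJ^{l-2\kappa}\cO^r
  \end{equation}
  vanishes to order $\kappa$ on $W(h)$. As $l-3\kappa-n\ge k$,
  Lemma~\ref{lem:contact} gives $h^{2\kappa}R\in\fa^E\cJ^k\cO^r$.
  By~\eqref{eq:null},
  \begin{equation}
    h^{2\kappa+E}R\in\cJ^kP\cO^r\subset\cJ^k\cN .
  \end{equation}
  We also have $h^{2\kappa+1}A_0w\in\cJ^k\cN$, because the columns of $A_0$ lie
  in $\cN$. Hence $h^{4\kappa+E+1}v\in\cJ^k\cN$, and $4\kappa+E+1\le5\kappa$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:extension}}\label{sub:proof}

Put $h=\sum_Vh_V$, the sum being over the irreducible components of $Z(P)$.
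Each $h_V$ vanishes on the components other than $V$, so $h=h_V$ on $V$. In
particular $h$ does not vanish identically on any component, and the dimension
drops. The module $\cN+h\cO^r$ is defined by the matrices $C$ and $(A\mid hC)$.
This presentation has the same $\cN^+$. So we obtain a pair of degree
$D^{O(N^2)}$.

Let $B'=\AR(\cN+h\cO^r)$ and $v\in\cN\cap\cJ^{k+8E+B'}\cO^r$. By the definition
of $B'$,
\begin{equation}
  v=v_1+hv_2,\qquad v_1\in\cJ^{k+8E}\cN,\quad v_2\in\cJ^{k+8E}\cO^r .
\end{equation}
Then $hv_2\in\cN$, so $v_2\in\cN_z$ at all points $z$ near $p$ where
$h(z)\ne0$. These include the points of every $W(h_V)$. By
Proposition~\ref{prop:division}, $h_Vv_2\in\cJ^k\cN$ for every $V$. Summing
over $V$ gives $hv_2\in\cJ^k\cN$, and therefore $v\in\cJ^k\cN$. \qed

\section{The local algebra}

We first bound the Artin--Rees number. We then apply the bound to radicals, and
finally to standard bases and multiplicities.

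\subsection{The Artin--Rees number}

\begin{Thm}\label{thm:main}
  If $\cN\subset\cO^r$ is sub-Noetherian of complexity $d$, then
  \begin{equation}
    \AR(\cN)\le(2d\delta)^{(2N)^{O(N)}} .
  \end{equation}
\end{Thm}
\begin{proof}
  Start from any pair $(P,\cN)$ of degree $D$. After at most $N+1$ applications
  of Proposition~\ref{prop:extension} the zero set is empty, and the
  Artin--Rees number is zero. Each application raises the degree to a power
  $O(N^2)$. Hence
  \begin{equation}\label{eq:pair-bound}
    \AR(\cN)\le D^{(2N)^{O(N)}} .
  \end{equation}

  Let $P$ be generated by the equations of $\IL$ given by (F1). They vanish on
  $\cL$, so $P\cO^r=0$. If $C$ is the identity matrix, then $\cN^+=\cO^r$ and
  $\AR(\cN^+)=0$. In that case $(P,\cN)$ is a pair of degree
  $(2Nd\delta)^{O(N)}$, and~\eqref{eq:pair-bound} proves the theorem.

  For general $C$, the case just proved applies to $\cN^+=\im(C\mid A)$ and
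  gives $\AR(\cN^+)\le\eff(d)$. So $(P,\cN)$ is a pair of degree $\eff(d)$, and
  we apply~\eqref{eq:pair-bound} once more.
\end{proof}

\begin{Cor}\label{cor:first}
  There is a number $B=\eff(d)$ for which the following hold. Here $\cN,\cN'$
  are sub-Noetherian submodules of $\cO^r$ of complexity $d$, and $A$ is a
  polynomial matrix of degree at most $d$ with $r\le d$ rows.
  \begin{enumerate}
  \item For every ideal $\fb\subset\cO$ we have $\cN:\fb^\infty=\cN:\fb^B$. In
    particular $(\sqrt\cI)^B\subset\cI$ for a sub-Noetherian ideal $\cI$ of
    complexity $d$.
  \item Let $\cJ\subset\cO$ be any ideal. If $v\in\im A$ and
    $Aw\equiv v\bmod\cJ^{k+B}$, then $A\tilde w=v$ for some
    $\tilde w\equiv w\bmod\cJ^k$.
  \item If $\cN+\fm^{B+1}\cO^r=\cN'+\fm^{B+1}\cO^r$, then $\cN=\cN'$.
  \item If $v$ is a polynomial vector of degree at most $d$ and $Aw\equiv v$ is
    solvable modulo $\fm^{B+1}$, then $Aw=v$ is solvable in $\cO$.
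  \end{enumerate}
\end{Cor}
\begin{proof}
  Take for $B$ the bound of Theorem~\ref{thm:main} in complexity $2d$.

  (1) Let $0\ne f\in\fb$ and $f^lv\in\cN$ with $l\ge B$. With
  $\cJ=\langle f\rangle$ we get $f^lv\in f^{l-B}\cN$, so $f^Bv\in\cN$. The
  powers $f^B$ with $f\in\fb$ generate $\fb^B$.

  (2) We have $Aw-v\in\cJ^k\im A$, that is, $Aw-v=Aw'$ with
  $w'\equiv0\bmod\cJ^k$. Take $\tilde w=w-w'$.

  (3) Put $\cN''=\cN+\cN'$. Then
  \begin{equation}
    \cN''\subset\cN+(\cN''\cap\fm^{B+1}\cO^r)\subset\cN+\fm\cN'' .
  \end{equation}
  Nakayama's lemma gives $\cN''=\cN$, and by symmetry $\cN''=\cN'$.

  (4) Apply (3) to $\im A$ and $\im(A\mid v)$.
\end{proof}

The Taylor coefficients on $\cL$ of a polynomial $F$ are the numbers
$\xi^\alpha F(p)/\alpha!$. So for fixed $N$ and $\delta$, part (4) decides
membership in an ideal with $s$ Noetherian generators of degree $d$ by linear
algebra, using a number of arithmetic operations polynomial in $d$ and $s$.

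Part (1) shows that saturation preserves our class. Suppose that $\fb$ is
generated by polynomials of degree at most $d$. A generic linear combination
$F$ of them avoids the associated primes of $\cO^r/\cN$ that do not contain
$\fb$. Then $\cN:\fb^\infty=\cN:F^B$, which is sub-Noetherian of complexity
$\eff(d)$.

\subsection{Radicals}

\begin{Thm}\label{thm:radical}
  Let $\cI\subset\cO$ be generated by polynomials of degree at most $d$. Then
  $\sqrt\cI$ is sub-Noetherian of complexity $\eff(d)$. In particular
  $\AR(\sqrt\cI)\le\eff(d)$.
\end{Thm}
\begin{proof}
  Let $P_0$ be generated by the given polynomials and the equations of $\IL$.
  Given $P_i$, apply subsection~\ref{sub:stratum} to each component $V$ of
  $Z(P_i)$, and put $P_{i+1}=P_i+\langle\sum_VH_V\rangle$. The dimension drops
  at each step. So the process ends after at most $N+1$ steps and produces
  $\eff(d)$ components $V$, with data of degree $\eff(d)$. The zero set of
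  $\cI$ is the union of the corresponding sets $W(H_V)$.

  Write $\fa_V$ for the ideal $\fa$ attached to $V$. By
  Lemma~\ref{lem:smooth}, at each point of $\cL$ where $H_V\ne0$ the generators
  of $\fa_V$ generate the full ideal of $W(H_V)$. By R\"uckert's
  Nullstellensatz, the germs at $p$ that vanish on $W(H_V)$ therefore form the
  ideal $\fa_V:H_V^\infty$. By Corollary~\ref{cor:first} this equals
  $\fa_V:H_V^B$ with $B=\eff(d)$. Hence
  \begin{equation}
    \sqrt\cI=\{f\in\cO: H_V^Bf\in\fa_V\text{ for all }V\}.
  \end{equation}
  This is a presentation~\eqref{eq:sub} with one row for each $V$.
\end{proof}

\subsection{Standard bases and non-isolated multiplicities}

Order the exponents $\alpha\in\N^n$ lexicographically by
$(|\alpha|,\alpha_1,\dots,\alpha_n)$. Hironaka's \emph{diagram}
$\fD(\cI)\subset\N^n$ of an ideal $\cI\subset\cO$ is the set of smallest
exponents of its nonzero elements. The minimal points of $\fD(\cI)$ for the
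coordinatewise order are its \emph{vertices}. They are the initial exponents of
a minimal standard basis. The diagram determines the Hilbert--Samuel function:
\begin{equation}\label{eq:HS}
  \dim_\C\cO/(\cI+\fm^{k+1})=\#\{\alpha\notin\fD(\cI):|\alpha|\le k\}.
\end{equation}

For an associated prime $\fp$ of $\cO/\cI$, let $\ell(\fp)\ge1$ be the length
of the largest submodule of finite length in $(\cO/\cI)_\fp$. If $\fp$ is
minimal, this is the usual multiplicity of the component. If $\fp$ is embedded,
it measures the embedded component independently of any primary decomposition.
Let $\mult(\cO/\fp)$ be the multiplicity at $p$ of the germ defined by $\fp$.

\begin{Thm}\label{thm:mult}
  Let $\cI\subsetneq\cO$ be a sub-Noetherian ideal of complexity $d$. Then all
  vertices of $\fD(\cI)$ have degree at most $\eff(d)$, and
  \begin{equation}\label{eq:adeg}
    \sum_{\fp}\ell(\fp)\mult(\cO/\fp)\le\eff(d),
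  \end{equation}
  where the sum runs over all associated primes of $\cO/\cI$.
\end{Thm}
\begin{proof}
  Let $B=\eff(d)$ be a bound for $\AR(\cI)$, and let $f_1,\dots,f_s$ generate
  $\cI$. These germs need not be Noetherian. Let $\hat f_i$ be their Taylor
  polynomials of degree $B$, and consider
  \begin{equation}
    K=\langle t^{B+1},\hat f_1(tx),\dots,\hat f_s(tx)\rangle:t^B\subset\C[x,t].
  \end{equation}
  This ideal contains $t$, and it is homogeneous for the grading $\deg x_i=1$,
  $\deg t=-1$. A form $v(x)$ of degree $l$ lies in $K$ if and only if
  \begin{equation}
    t^Bv\equiv\sum w_i(x,t)\,f_i(tx)\mod t^{B+1}
  \end{equation}
  for some $w_i$ that are homogeneous of degree $l-B$ in this grading.
  Comparing the coefficients of $1,t,\dots,t^B$, we see that this means
  \begin{equation}
    v\in\fm^{\max(l-B,0)}\cI+\fm^{l+1}.
  \end{equation}
  Since $\cI\cap\fm^l\subset\fm^{\max(l-B,0)}\cI$, it follows that $K|_{t=0}$
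  is exactly the ideal of initial forms of $\cI$.

  By Hermann's theorem, the solutions of one homogeneous linear equation with
  coefficients of degree at most $D$ in $n+1$ variables are generated in degree
  at most $(2D)^{2^{n+1}}$, whatever the number of unknowns
  (\cite{Her}, \cite[Theorem~3.2]{Asc}). So $K|_{t=0}$ is generated in degree
  $\eff(d)$. The diagram $\fD(\cI)$ is the set of leading exponents of this
  homogeneous ideal for a reverse lexicographic order. By Dub\'e's theorem
  \cite{Dub}, an ideal generated in degree at most $D$ has a Gr\"obner basis of
  degree at most $2(D^2/2+D)^{2^{n-1}}$. Hence the vertices have degree at most
  $B_1=\eff(d)$.

  For $0\le e\le n$, let $\cI_e/\cI$ be the largest submodule of $\cO/\cI$ of
  dimension at most $e$. Let $a_e$ be the part of the sum~\eqref{eq:adeg} with
  $\dim\cO/\fp=e$. By the associativity formula, $a_e$ is the $e$-dimensional
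  multiplicity of $\cI_e/\cI$. By~\eqref{eq:HS} and the ordinary Artin--Rees
  lemma, the set $\Sigma=\fD(\cI_e)\setminus\fD(\cI)$ satisfies
  \begin{equation}\label{eq:growth}
    \#\{\alpha\in\Sigma:|\alpha|\le k\}=a_e\frac{k^e}{e!}+o(k^e).
  \end{equation}
  Suppose that $\alpha\in\Sigma$ and $\alpha_i\ge B_1$. Increasing $\alpha_i$
  keeps the point in $\fD(\cI_e)$. It also keeps the point outside $\fD(\cI)$,
  because no vertex has a coordinate larger than $B_1$. By~\eqref{eq:growth},
  at most $e$ coordinates of $\alpha$ can therefore be $\ge B_1$. Counting such
  points gives $a_e\le\binom neB_1^{n-e}$, and so $\sum_e a_e\le(B_1+1)^n$.
\end{proof}

For $n=2$, write $F\onL=hf$ and $G\onL=hg$ with $f,g$ coprime and $h\ne0$, and
let $\cI=\langle hf,hg\rangle$. Then
$\cO/\langle f,g\rangle\cong\langle h\rangle/\cI$ is a submodule of finite
length in $\cO/\cI$. So its dimension is at most $\eff(d)$. Removing further
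factors from $f$ and $g$ can only decrease this dimension, and we recover the
main theorem of \cite{BN12}.

Since the bounds do not depend on the leaf, the local algebra varies
algebraically with the base point.

\begin{Cor}
  Let $F_1,\dots,F_s$ be polynomials of degree at most $d$. For $z\in\IL$ let
  $\cI_z$ be the ideal that they generate on the leaf through $z$, in the
  coordinates $x-x(z)$. For every $\fD$, the set
  $\{z\in\IL:\fD(\cI_z)=\fD\}$ is a Boolean combination of hypersurfaces of
  degree $\eff(d)$.
\end{Cor}
\begin{proof}
  By Theorem~\ref{thm:mult}, $\fD(\cI_z)$ is determined by its points of degree
  at most $B_1=\eff(d)$. Form the matrix whose columns are the Taylor
  coefficients, up to order $B_1$, of the germs $(x-x(z))^\beta F_i$ with
  $|\beta|\le B_1$. An exponent $\alpha$ with $|\alpha|\le B_1$ lies in
  $\fD(\cI_z)$ exactly when row $\alpha$ is independent of the preceding rows.
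  The matrix has at most $(B_1+1)^n$ rows, and its entries are polynomials in
  $z$ of degree at most $d+\delta B_1$. So these rank conditions are expressed
  by minors of degree $\eff(d)$.
\end{proof}

\begin{Rem}\label{rem:MM}
  The double exponential in Theorem~\ref{thm:main} is necessary already for
  $m=0$. Mayr and Meyer \cite{MM} constructed polynomials $F,F_i$ of bounded
  degree such that $F\in\langle F_i\rangle$, but every representation of $F$ has
  degree doubly exponential in the number of variables. Homogenize them with a
  new variable $t$, obtaining $\tilde F,\tilde F_i$. The least $l$ with
  $t^l\tilde F\in\langle\tilde F_i\rangle$ is then doubly exponential. By
  homogeneity it is the same in the local ring at the origin. By the proof of
  Corollary~\ref{cor:first}(1), it is a lower bound for the Artin--Rees number.
  We do not know whether the dependence on $m$ can be made singly exponential
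  when $n$ is fixed.
\end{Rem}

\section{Appendix}

We prove the lemma on arcs used in Lemma~\ref{lem:contact}, in the notation of
subsection~\ref{sub:stratum}. It plays the role that the extension lemma plays
in \cite{BN12}. The difficulty is that the equations of $V$ and of $\cL$ are in
general dependent along their intersection, so Newton's method applies only to
some of them. The remaining equations of $\cL$ are first integrals, and for
that reason they hold automatically.

\begin{Lem}\label{lem:lift}
  Let $h$ be a multiple of $H$, and let $\gamma$ be a holomorphic arc in
  $(\cL,p)$. Put $a=\ord_\gamma\fa$ and $b=\ord_\gamma h$, and assume that
  $2b<a<\infty$. Then there is a holomorphic arc $\tilde\gamma$ in $(\cL,p)$
  such that $\tilde\gamma\equiv\gamma\bmod t^{a-b}$ and
  $\tilde\gamma(t)\in W(h)$ for small $t\ne0$.
\end{Lem}
\begin{proof}
  By Lemma~\ref{lem:u}, along $\cL$ the forms $\omega_j$ are combinations of
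  the $du_j$ with holomorphic coefficients. So $\Gamma\onL$ is a holomorphic
  combination of maximal minors of the Jacobian matrices of the maps
  \begin{equation}
    U=(G_1,\dots,G_e,u_{j_1},\dots,u_{j_q})\colon(X,p)\to\C^{m+c}.
  \end{equation}
  Choose one such map and one such minor $\Theta$ with
  $b'=\ord_\gamma\Theta\le\ord_\gamma\Gamma\le b$. Since $u$ vanishes on
  $\gamma$, we have $\ord_\gamma U\ge a>2b'$.

  We apply Newton's lemma in Tougeron's form \cite{Tou}, and recall the
  argument. Let $M(t)$ be the square matrix along $\gamma$ whose determinant is
  $\theta(t)=\Theta(\gamma(t))$. We look for
  $\tilde\gamma=\gamma+\theta\zeta$, where $\zeta$ involves only the $m+c$
  coordinates of the minor. We have
  \begin{equation}
    U(\gamma+\theta\zeta)=\theta^2\eta(t)+\theta M\zeta+\theta^2S(t,\zeta).
  \end{equation}
  Here $\eta$ is holomorphic of order at least $a-2b'>0$, and $S$ is
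  holomorphic and vanishes to second order at $\zeta=0$. Let $M^*$ be the
  adjugate of $M$. The equation $U(\tilde\gamma)=0$ is equivalent to
  \begin{equation}
    \zeta+M^*\eta+M^*S(t,\zeta)=0 .
  \end{equation}
  By the implicit function theorem it has a holomorphic solution $\zeta(t)$ of
  order at least $a-2b'$. Thus $U(\tilde\gamma)=0$ and
  $\tilde\gamma\equiv\gamma\bmod t^{a-b'}$.

  Since $a-b'\ge a-b>b\ge b'$, we have $\tilde\gamma(0)=p$, and neither $h$ nor
  $\Theta$ vanishes identically on $\tilde\gamma$. For small $t\ne0$ we have
  $G(\tilde\gamma(t))=0$ and $Q(\tilde\gamma(t))\ne0$, so
  $\tilde\gamma(t)\in V\subset\IL$.

  It remains to show that $\tilde\gamma$ lies in $\cL$. By Lemma~\ref{lem:u},
  the forms $dG_1,\dots,dG_e,du_1,\dots,du_m$ have rank at most $m+c$ at
  $\tilde\gamma(t)$. The $m+c$ components of $dU$ are independent there. So
  every $du_j$ is a linear combination of the components of $dU$, and these
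  annihilate the velocity of $\tilde\gamma$. Hence every $u_j$ is constant
  along $\tilde\gamma$. The constant is $u_j(p)=0$, and therefore
  $\tilde\gamma\subset\cL$.
\end{proof}

\end{document}
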